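\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amssymb}
\usepackage{tikz}
\usetikzlibrary{cd}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cores}{cor}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\QZ}{\bbQ_\ell/\bbZ_\ell}
\newcommand{\too}{\longrightarrow}
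\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title[Cup products and Brauer groups of surfaces]{Cup products, weighted intersections, and Brauer groups of surfaces without roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Brauer class of $\ell$-power order over a field of transcendence degree at most two over $\bbF_p$ is split by a Galois extension whose group is an $\ell$-group. No roots of unity are assumed. The proof rests on a form of the Bass--Tate lemma for constant field extensions of arbitrary degree, obtained by averaging over the intersection points of curves on a surface.
\end{abstract}
\maketitle

\tableofcontents

\begin{flushright}
\itshape Toute puissance est faible, \`a moins que d'\^etre unie.\\
\normalfont --Jean de La Fontaine (1621--1695),\\
\textit{Le Vieillard et ses Enfants}
\end{flushright}

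\section{Introduction}

The purpose of this paper is to split Brauer classes on surfaces over finite fields without adjoining roots of unity. Let $F$ be a field, let $\ell$ be a prime, and write $\Br(F)\{\ell\}$ for the $\ell$-primary part of the Brauer group. We begin with three related questions; see \cite{ABGV} for a survey of the problem of generation by cyclic algebras.

\begin{enumerate}
\item The cup product of a character $\chi\in H^1(F,\QZ)$ with an element $b\in F^*$ is the class of a cyclic algebra. If $F$ contains all $\ell$-power roots of unity, these classes generate $\Br(F)\{\ell\}$, by the theorem of Merkurjev and Suslin \cite{MS}.
\begin{question}\label{Q1}
For which other fields is $\Br(F)\{\ell\}$ generated by cyclic algebras?
\end{question}

\item The same theorem gives every class in $\Br(F)\{\ell\}$ a solvable splitting field. That field contains $\mu_\ell$, so its degree may involve the primes dividing $\ell-1$.
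\begin{question}\label{Q2}
Is every class in $\Br(F)\{\ell\}$ split by a Galois extension of $\ell$-power degree? In particular, is $\Br(F)\{\ell\}$ zero when $F$ has no cyclic extension of degree $\ell$?
\end{question}

\item For a finite extension $L/F$, let $\{F^*,L^*\}\subset K_2(L)$ be the subgroup generated by the symbols with one entry in $F$. It is all of $K_2(L)$ when $[L:F]\le 3$ \cite{BassTate,Merkurjev}, but not always when $[L:F]=4$ \cite{Becher}. The extension $F(\mu_\ell)/F$ links this subgroup with the two questions above.
\begin{question}\label{Q3}
How much of $K_2(L)$ does $\{F^*,L^*\}$ account for when the degree is large?
\end{question}
\end{enumerate}

\subsection*{Main results}

We answer Question \ref{Q2} for all fields of transcendence degree at most two over a finite field, and for all primes.

\begin{theorem}\label{splitting}
Let $F$ be a field of transcendence degree at most two over $\bbF_p$, let $\ell$ be a prime, and let $\alpha\in\Br(F)\{\ell\}$.
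\begin{enumerate}
\item For some $n$, the class $\alpha$ becomes a sum of classes of cyclic algebras of $\ell$-power degree over $F\cdot\bbF_{p^{\ell^n}}$.
\item The class $\alpha$ is split by a finite Galois extension of $F$ whose group is a metabelian $\ell$-group.
\item If $F$ has no cyclic extension of degree $\ell$, then $\Br(F)\{\ell\}=0$.
\end{enumerate}
\end{theorem}

Thus every central simple algebra over the function field of a surface over a finite field is similar to a crossed product of a nilpotent group. The theorem follows from a statement about cup products, valid for every Tate twist. Its case $i=2$ is contained in \cite{MS}, and its case $i=1$ answers Question \ref{Q1} for the fields concerned.

\begin{theorem}\label{cup}
Let $\ell\neq p$, and let $k$ be an algebraic extension of $\bbF_p$ with no extension of degree $\ell$. Let $F/k$ be finitely generated of transcendence degree two. For every integer $i$, the cup product
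\begin{equation*}
F^*\otimes H^1(F,\QZ(i-1))\too H^2(F,\QZ(i))
\end{equation*}
is surjective. In particular, $\Br(F)\{\ell\}$ is generated by cyclic algebras.
\end{theorem}

Most of the paper is devoted to the following answer to Question \ref{Q3}. It places no restriction on the degree.

\begin{theorem}\label{symbols}
Let $k$ be an infinite algebraic extension of $\bbF_p$, and let $F/k$ be finitely generated of transcendence degree two. Let $L$ be the compositum of $F$ with a finite extension of $k$. For every prime $\ell\ne p$,
\begin{equation*}
\bigl(K_2(L)/\{F^*,L^*\}\bigr)\otimes\QZ=0 .
\end{equation*}
\end{theorem}

The general results on Question \ref{Q2} that we know are Merkurjev's, for $[F(\mu_\ell):F]\le3$ \cite{Merkurjev}, and Matzri's, for $\ell=5$ \cite{Matzri}. Class field theory treats global fields. For function fields of $p$-adic curves there is the work of Saltman \cite{Saltman} and of Brussel, McKinnie and Tengan \cite{BMT}. To our knowledge, the case of surfaces over finite fields was open. We do not settle Question \ref{Q2} for arbitrary fields: our argument uses both the dimension and the finite constants (see \S\ref{limits}).

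\subsection*{Symbols as weighted intersections}

The proof of Theorem \ref{symbols} passes to the dual of the Gersten complex of a smooth model of $F$, using the translation
\begin{align*}
\text{Linear forms on tame symbols}\quad&\longleftrightarrow\quad\text{Real weights on branches of curves},\\
\text{Value on }\{b,\xi\}\quad&\longleftrightarrow\quad\text{Weighted intersection of $\dv b$ and $\dv\xi$}.
\end{align*}
A linear form that kills the symbols with one entry in $F$ gives identities of the shape
\begin{equation*}
\sum_{P\in B\cap C}f(B,P)=\sum_{P\in B\cap C}g(C,P),
\end{equation*}
where $B$ and $C$ move in linear systems. We restrict to pairs whose intersection points all lie in one large finite field. The terms are then nearly uncorrelated, and a variance computation forces $f$ and $g$ to depend on $P$ alone. Such weights vanish on all tame symbols, by reciprocity.

Each ingredient has a precedent. The variance computation is of the kind used in the Tur\'an--Kubilius inequality \cite{Kubilius} and in Garland's vanishing theorem \cite{Garland}. Lemma \ref{mixing} is a close relative of Tao's algebraic regularity lemma \cite{Tao}. Lemma \ref{monodromy} uses Harris's method for computing monodromy groups \cite{Harris}. The passage from Theorem \ref{symbols} to cyclic algebras, by the projection formula, is the one used in small degree in \cite{Merkurjev}.

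The tools are collected in \S\ref{prelim}, and the variance computation is carried out in \S\ref{weights}. The three theorems are proved in \S\ref{proofs} and compared with earlier results in \S\ref{examples}.

\subsection*{Notations and conventions}

From now on $k$ is an infinite algebraic extension of $\bbF_p$, with algebraic closure $\bar k$. Except in Theorem \ref{splitting}, $\ell\ne p$. Varieties are geometrically irreducible. A statement holds for a \emph{general} $k$-point if it holds for all $k$-points of some dense open subset. Every variety over $k$ has a Zariski dense set of $k$-points, by the Lang--Weil estimate \cite{LangWeil}.

A morphism of varieties is \emph{connected} if it is dominant and its generic fibre is geometrically irreducible. Composites of connected morphisms are connected. Under a connected morphism, a general $k$-point of the target lifts to a $k$-point of any given dense open subset of the source.

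\section{Preliminaries}\label{prelim}

Let $S$ be a smooth projective surface over $k$, with a very ample line bundle $\cO(1)$. Put $\bar S=S\otimes_k\bar k$, $F=k(S)$ and $\bar F=\bar k(S)$. Curves and points are taken on $\bar S$.

\subsection{The Gersten complex \cite{Quillen}}

A \emph{branch} $\delta$ of an integral curve $D$ is a closed point of the normalization of $D$. Its \emph{centre} is its image in $\bar S$. If $E$ is a divisor not containing $D$, we write $(\delta\cdot E)$ for the order at $\delta$ of a local equation of $E$. There is a complex
\begin{equation}\label{gersten}
K_2(\bar F)\overset{\partial}{\too}\bigoplus_D\bar k(D)^*\overset{\dv}{\too}\bigoplus_P\bbZ ,
\end{equation}
where the $D$-component of $\partial\{a,b\}$ is the restriction to $D$ of $(-1)^{v_D(a)v_D(b)}\,b^{v_D(a)}a^{-v_D(b)}$. We call an element $f=(f_D)$ of the kernel of $\dv$ a \emph{cycle}. This means that, for every point $P$, the orders $\ord_\delta f$ at the branches centred at $P$ add up to zero.

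The following known fact lets us ignore the kernel of $\partial$.

\begin{lemma}\label{unramified}
Let $S_0$ be a smooth projective surface over a finite field of characteristic $p$, with function field $F_0$. Suppose that $\gamma\in K_2(F_0)$ has trivial tame symbol along every curve of $S_0$. Then there is $c\ge1$ such that $c\gamma\in\ell^nK_2(F_0)$ for all $n$.
\end{lemma}

\begin{proof}
The image of $\gamma$ in $H^2(F_0,\mu_{\ell^n}^{\otimes2})$ has no residues, so by purity it comes from $H^2(S_0,\mu_{\ell^n}^{\otimes2})$. The groups $H^j(S_0,\QZ(2))$ are finite for $j=1,2$, as a consequence of the Weil conjectures \cite[Th\'eor\`eme 2]{CSS}. The product $c$ of their orders kills $H^2(S_0,\mu_{\ell^n}^{\otimes2})$ for all $n$. Finally, $K_2(F_0)/\ell^n\to H^2(F_0,\mu_{\ell^n}^{\otimes2})$ is an isomorphism \cite{MS}.
\end{proof}

\subsection{Rich linear systems}

We identify a linear system with the projective space of its members.

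\begin{definition}
Let $e\ge1$. A linear system $V\subset H^0(\bar S,\cO(m))$ is \emph{$e$-rich} if its base locus is finite and it contains $h\cdot H^0(\bar S,\cO(e))$ for some nonzero section $h$ of $\cO(m-e)$.
\end{definition}

Such a system embeds the complement of $\{h=0\}$, so its general member is integral by Bertini's theorem. If $\cI$ is the ideal of a finite subscheme, then for large $m$ the system $H^0(\bar S,\cI(m))$ is $e$-rich and has that subscheme as its base scheme.

\begin{lemma}\label{monodromy}
Let $V$ be $e$-rich, and let $D_1,\dots,D_s$ be distinct integral curves not contained in $\{h=0\}$. Let $Q$ be a set of at most $e-4$ points outside $\{h=0\}$, none of which is a singular point of any $D_j$. Then a general member $A$ of $V$ through $Q$ meets each $D_j$ transversally away from the base points of $V$.

Let $\Omega_j$ be the set of points of $A\cap D_j$ which are neither base points nor in $Q$. As $A$ varies, the monodromy group of the sets $\Omega_j$ is the full product of their symmetric groups. Equivalently, the space of general $A$ with an ordering of every $\Omega_j$ is irreducible.
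\end{lemma}

\begin{proof}
Sections of $\cO(e)$ take arbitrary values on any subscheme of length at most $e+1$. Let $T$ be a subscheme of length at most $e$, disjoint from $\{h=0\}$. Then:
\begin{enumerate}
\item[(a)] the restriction $V\to H^0(T,\cO(m))$ is surjective;
\item[(b)] if $\delta$ is a branch of some $D_j$ centred outside $T$, the least order $m_\delta$ of $V$ at $\delta$ is attained by a section vanishing on $T$.
\end{enumerate}
For (b), take $v\in V$ of order $m_\delta$. Choose $u\in H^0(\bar S,\cO(e))$ which vanishes at the centre of $\delta$ and satisfies $hu=v$ on $T$. Then $v-hu$ has the required properties.

Let $\Sigma$ be the finite set of branches of the $D_j$ centred in $Q$, on $\{h=0\}$, or at a singular point of $\bigcup D_j$. Let $D_j^\circ$ be the complement in $D_j$ of these centres. Let $U$ be the open set of members through $Q$ which have order one at the branches centred in $Q$, and order $m_\delta$ at the other $\delta\in\Sigma$. It is nonempty by (a) and (b). Note that $m_\delta=0$ unless $\delta$ is centred at a base point.

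The scheme $I_j=\{(A,P)\in U\times D_j^\circ: P\in A\}$ is finite and flat over $U$. By (a), it is open in a projective bundle over $D_j^\circ$, so it is smooth and irreducible. Tangency to $D_j$ at a given point of $D_j^\circ$ imposes two conditions, so $I_j\to U$ is generically \'etale. This proves the first assertion. By (a) again, the complement of the diagonal in $I_j\times_UI_j$ is irreducible. So the monodromy is doubly transitive on $\Omega_j$.

Fix $P\in D_j^\circ$, and let $A$ be general among the members through $Q$ which are tangent to $D_j$ at $P$. By (a) and (b), $A$ lies in $U$ and has contact of order exactly two at $P$. It has no other tangency with any $D_i^\circ$, because a tangency at a given point imposes two further conditions. Over the henselization of $U$ at $A$, the scheme $\coprod I_i$ therefore consists of sections and one local component of degree two. That component is regular, hence irreducible. So the monodromy group contains a transposition of two points of $\Omega_j$. Together with double transitivity, this proves the lemma.
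\end{proof}

\subsection{Conditional expectations over finite fields}

Consider a commutative square of connected morphisms of varieties over a finite field:
\begin{equation*}
\begin{tikzcd}
X\arrow[r,"u"]\arrow[d,"v"']\arrow[dr,"w"]&Y\arrow[d]\\
Z\arrow[r]&W .
\end{tikzcd}
\end{equation*}
After shrinking $X$ and replacing $Y,Z,W$ by its images, the maps are flat and surjective with geometrically irreducible fibres. This remains true under any further shrinking of the same kind. The products $X\times_ZX$ and $Y\times_WY$ are then geometrically irreducible.

We say that $u$ and $v$ are \emph{independent over $w$} if $X\times_ZX\to Y\times_WY$ is connected. This holds, in particular, if $X\to Y\times_WZ$ is connected.

\begin{lemma}\label{mixing}
Suppose that $u$ and $v$ are independent over $w$. For every sufficiently small dense open subset $X^\circ\subset X$ there is a constant $c$ with the following property. Let $\bbF_q$ be a large field of definition, and give $X^\circ(\bbF_q)$ the uniform probability. Then every real function $f$ of $u$ satisfies
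\begin{equation*}
\|\bbE(f\mid v)-\bbE(f\mid w)\|\le c\,q^{-1/4}\|f\|,
\end{equation*}
where the norms are $L^2$ norms.
\end{lemma}

\begin{proof}
Write $\rho\colon X_2\to Y_2$ for the map $X\times_ZX\to Y\times_WY$. Choose a dense open subset $X_2'\subset X_2$, stable under the exchange of factors, on which the nonempty fibres of $\rho$ are geometrically irreducible of dimension $\dim X_2-\dim Y_2$. Take $X^\circ$ inside the projection of $X_2'$. Replace $X$ by $X^\circ$, and shrink the other varieties accordingly. Now every fibre of either projection $X_2\to X$ is geometrically irreducible and meets $X_2'$.

Let $\nu$ be the law on $X_2(\bbF_q)$ of two uniform points that are conditionally independent given $v$. Let $\mu$ be the law of $u$, and let $\lambda$ be the law on $Y_2(\bbF_q)$ of two copies of $u$ that are conditionally independent given $w$. The Lang--Weil estimate is uniform in families. So each point has $\nu$-mass $q^{-\dim X_2}(1+O(q^{-1/2}))$, and each point has $\lambda$-mass $q^{-\dim Y_2}(1+O(q^{-1/2}))$. For a suitable constant $c_1$, the measure
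\begin{equation*}
\kappa=(1-c_1q^{-1/2})\,\rho_*(\nu|_{X_2'})
\end{equation*}
is therefore at most $\lambda$, as well as at most $\rho_*\nu$. Both of its marginals are at least $(1-O(q^{-1/2}))\mu$, since $X_2'$ is dense in every fibre of both projections.

Hence $\rho_*\nu-\kappa$ and $\lambda-\kappa$ are positive measures whose marginals are at most $O(q^{-1/2})\mu$. By the Cauchy--Schwarz inequality, the integral of $f(y)f(y')$ against either of them is $O(q^{-1/2})\|f\|^2$. The integrals against $\rho_*\nu$ and $\lambda$ are $\|\bbE(f\mid v)\|^2$ and $\|\bbE(f\mid w)\|^2$. Since $w$ is a function of $v$, their difference is $\|\bbE(f\mid v)-\bbE(f\mid w)\|^2$.
\end{proof}

\section{Weighted intersections}\label{weights}

\subsection{Weights}\label{weightdef}

A \emph{weight} is a real function $z$ on the set of all branches of all integral curves. If $D$ is smooth at $P$, we write $z(D,P)$ for its value on the corresponding branch. For divisors $E,E'$ without common components, put
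\begin{equation*}
\pair{E}{E'}=\sum_{D\subset E}\ \sum_{\delta\text{ on }D}v_D(E)\,(\delta\cdot E')\,z(\delta)-\sum_{D\subset E'}\ \sum_{\delta\text{ on }D}v_D(E')\,(\delta\cdot E)\,z(\delta).
\end{equation*}
This pairing is biadditive. Let $\pair{E}{E'}_P$ be the contribution of the branches centred at $P$. For integral curves which are smooth at $P$,
\begin{equation}\label{smoothcase}
\pair{B}{C}_P=(B\cdot C)_P\,\bigl(z(B,P)-z(C,P)\bigr).
\end{equation}

A weight defines a linear form $z(f)=\sum_\delta z(\delta)\ord_\delta f$ on the middle term of \eqref{gersten}. Every real linear form arises in this way: it kills the torsion group $\bar k^*$, and a linear form on the principal divisors of a curve extends to all divisors. If $\dv a$ and $\dv b$ have no common component, then
\begin{equation*}
z(\partial\{a,b\})=\pair{\dv a}{\dv b}.
\end{equation*}

\begin{definition}
A weight is \emph{balanced} if $\pair{\dv b}{\dv\xi}=0$ whenever $b\in F^*$, $\xi\in\bar F^*$, and the two divisors have no common component.
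\end{definition}

We may \emph{renormalize} a weight by adding to it a function of the curve alone. Principal divisors have degree zero, so this changes neither the linear form nor the property of being balanced.

\subsection{Ordered intersections}

Fix a finite extension $k'/k$ of degree $r$, and let $\sigma$ run over $\Gal(k'/k)$. We use linear systems of two kinds:
\begin{itemize}
\item a system $\cB$ of the \emph{first kind} is defined over $k$ and is $(2r+4)$-rich;
\item a system $\cC$ of the \emph{second kind} is defined over $k'$ and is $7$-rich.
\end{itemize}
Let $W$ and $R\cC$ be the Weil restrictions from $k'$ to $k$ of $S_{k'}$ and $\cC$. Thus $W(k)=S(k')$ and $R\cC(k)=\cC(k')$. A geometric point of $W$ is a tuple $P=(P^\sigma)$ of points of $\bar S$. A geometric point of $R\cC$ is a tuple $C=(C^\sigma)$ with $C^\sigma\in\sigma\cC$.

The \emph{flag varieties} of the two systems are the $k$-varieties
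\begin{equation*}
Y=\{(B,P)\in\cB\times W: P^\sigma\in B\text{ for all }\sigma\},\qquad
Z=\{(C,P)\in R\cC\times W: P^\sigma\in C^\sigma\text{ for all }\sigma\},
\end{equation*}
where we keep only integral curves and smooth points on them. Let $Y_2=Y\times_{\cB}Y$ and $Z_2=Z\times_{R\cC}Z$. The projections
\begin{equation*}
Y_2\to Y\to\cB,\qquad Z_2\to Z\to R\cC,\qquad Y_2\to W\times W,\qquad Z_2\to W\times W
\end{equation*}
are connected. Indeed, their general fibres are open in products of integral curves or of projective spaces.

Consider the open set of pairs $(B,C)\in\cB\times\cC$ such that:
\begin{itemize}
\item $B$ and $C$ are distinct integral curves;
\item at each common base point of the two systems, the intersection multiplicity takes its least value on $\cB\times\cC$;
\item all the other intersections are transversal.
\end{itemize}
This set is nonempty by Lemma \ref{monodromy}. We call those other intersections the \emph{moving points}. Their number $n$ is constant, and $n\ge2$. Let $X$ be the $k$-scheme of tuples
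\begin{equation*}
(B,C,P_1,\dots,P_n)\in\cB\times R\cC\times W^n
\end{equation*}
such that, for every $\sigma$, the pair $(B,C^\sigma)$ satisfies these conditions and $P_1^\sigma,\dots,P_n^\sigma$ are its moving points. The symmetric group $\mathfrak S_n$ acts on $X$.

\begin{lemma}\label{independent}
The scheme $X$ is geometrically irreducible, and:
\begin{enumerate}
\item the map $(B,P_1,P_2)\colon X\to Y_2$ is connected;
\item the map $(C,P_1,P_2)\colon X\to Z_2$ is connected;
\item the maps $(B,P_1,P_2)\colon X\to Y_2$ and $(C,P_1)\colon X\to Z$ are independent over $P_1\colon X\to W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\bar k$. Forgetting $P_3,\dots,P_n$ is an \'etale map from $X$ to the incidence variety of tuples $(B,C,P_1,P_2)$. Birationally, the latter is a product of projective bundles over $Y_2$, and also a projective bundle over $Z_2$. So every component of $X$ dominates both $Y_2$ and $Z_2$.

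In (1), a general fibre parametrizes, for each $\sigma$, a member of $\sigma\cC$ through two given points of $B$ with an ordering of the remaining moving points. It is irreducible by Lemma \ref{monodromy}. This also shows that $X$ is irreducible.

In (2), a general fibre parametrizes a member of $\cB$ through $2r$ given points, with orderings of its remaining moving points on the $r$ distinct curves $C^\sigma$. Lemma \ref{monodromy} applies because $\cB$ is $(2r+4)$-rich.

For (3), consider $X\times_ZX\to Y_2\times_WY_2$. As before, the source is generically \'etale over a product of projective bundles over the target. A general point of the target consists of two distinct curves $B,B'$ and, for each $\sigma$, three points: one on both curves, one on $B$, and one on $B'$. The fibre parametrizes, for each $\sigma$, a member of $\sigma\cC$ through these three points, with orderings of its remaining moving points on $B$ and on $B'$. It is irreducible by Lemma \ref{monodromy}, because $\cC$ is $7$-rich.
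\end{proof}

\subsection{The variance computation}

\begin{proposition}\label{variance}
Let $z$ be a balanced weight, and let $\cB$ and $\cC$ be of the first and second kind. There are real functions $a$ on $\cB(k)$, $a'$ on $\cC(k')$ and $\beta$ on $S(k')$ such that
\begin{equation*}
z(B,P)=a(B)+\beta(P),\qquad z(C,P)=a'(C)+\beta(P)
\end{equation*}
for general $(B,P)\in Y(k)$ and general $(C,P)\in Z(k)$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Fix distinct integral members $B_*\in\cB(k)$ and $C_*\in\cC(k')$. For a general $k$-point of $X$, we have $\pair{B-B_*}{C-C_*}=0$. So $\pair BC$ is a function of $B$ plus a function of $C$.

The contribution of the common base points to $\pair BC$ has the same form. Indeed, the intersection multiplicity at such a point is minimal. So for every branch $\delta$ of $B$ centred there, $(\delta\cdot C)$ is the least order of $\cC$ at $\delta$, which depends only on $B$. The same holds with $B$ and $C$ exchanged.

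By \eqref{smoothcase}, there are therefore functions $a$ and $a'$ such that $f(B,P)=z(B,P)-a(B)$ and $g(C,P)=z(C,P)-a'(C)$ satisfy
\begin{equation}\label{identity}
\sum_{i=1}^nf(B,P_i)=\sum_{i=1}^ng(C,P_i)
\end{equation}
on the $k$-points of a dense open subset $X^\circ\subset X$.

\medskip\noindent
\emph{Step 2.} By Lemma \ref{independent}, the following pairs of maps are independent:
\begin{itemize}
\item $(B,P_1)$ and $(B,P_2)$, over $B$;
\item $(C,P_1)$ and $(C,P_2)$, over $C$;
\item $(B,P_1,P_2)$ and $(C,P_1)$, over $P_1$.
\end{itemize}
Shrink $X^\circ$ so that it is $\mathfrak S_n$-stable and Lemma \ref{mixing} applies to all three pairs. All these varieties and maps descend to a finite subfield of $k$. Let $\bbF_q\subset k$ be a large finite field containing it, and give $X^\circ(\bbF_q)$ the uniform probability. Put $\epsilon=cq^{-1/4}$, where $c$ is the largest of the three constants. Since $k$ is infinite, we may assume that $2n\epsilon<1$.

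Let $\beta_q(P)$ be the conditional expectation of $g(C,P_1)$ given $P_1=P$. Put
\begin{equation*}
f_i=f(B,P_i)-\beta_q(P_i),\qquad g_i=g(C,P_i)-\beta_q(P_i).
\end{equation*}
By \eqref{identity}, the sums $\sum f_i$ and $\sum g_i$ are the same random variable $\Phi$. By symmetry, the norms $\varphi=\|f_i\|$ and $\psi=\|g_i\|$ do not depend on $i$.

\medskip\noindent
\emph{Step 3.} Symmetry also gives $\bbE(f_1\mid B)=\bbE(f_2\mid B)$. So the first independence yields
\begin{equation*}
\bbE(f_1f_2)\ge\|\bbE(f_1\mid B)\|^2-\epsilon\varphi^2\ge-\epsilon\varphi^2 .
\end{equation*}
The second yields $\bbE(g_1g_2)\ge-\epsilon\psi^2$ in the same way. Expanding $(\sum f_i)^2$ and $(\sum g_i)^2$, we get
\begin{equation*}
2\|\Phi\|^2\ge(n-n^2\epsilon)(\varphi^2+\psi^2).
\end{equation*}
On the other hand, $\bbE(g_1\mid P_1)=0$ by the choice of $\beta_q$. Both $f_1$ and $f_2$ are functions of $(B,P_1,P_2)$, so the third independence yields $|\bbE(f_jg_1)|\le\epsilon\varphi\psi$ for $j=1,2$. By symmetry, the same bound holds for every $\bbE(f_jg_i)$. Expanding $(\sum f_j)(\sum g_i)$, we get
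\begin{equation*}
2\|\Phi\|^2\le2n^2\epsilon\varphi\psi\le n^2\epsilon(\varphi^2+\psi^2).
\end{equation*}
As $2n\epsilon<1$, the two inequalities force $\varphi=\psi=0$.

\medskip\noindent
\emph{Step 4.} Thus $f(B,P_1)$ and $g(C,P_1)$ are equal on $X^\circ(\bbF_q)$, and depend only on $P_1$. This holds for all large $\bbF_q\subset k$, hence on $X^\circ(k)$. Call the common value $\beta(P_1)$, and extend $\beta$ arbitrarily to $S(k')$. The maps $X\to Y$ and $X\to Z$ are connected, so general $k$-points of $Y$ and $Z$ lift to $X^\circ(k)$. The proposition follows.
\end{proof}

\subsection{Several systems at once}

\begin{corollary}\label{choice}
Let $z$ be balanced. Let $\cB_1,\dots,\cB_s$ be systems of the first kind, and $\cC_1,\dots,\cC_t$ systems of the second kind. We can choose distinct integral curves $B_i\in\cB_i(k)$ and $C_j\in\cC_j(k')$, in any prescribed dense open subsets of the systems, and renormalize $z$, so that for all $i,j$:
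\begin{enumerate}
\item $\pair{B_i}{C_j}_P=0$ unless $P$ is a base point of both $\cB_i$ and $\cC_j$;
\item $\pair{B_i}{C_j}=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Add to the lists the complete systems $\cB_0=|\cO(2r+4)|$ and $\cC_0=|\cO(7)|$.

We first show that one function $\beta$ serves for all the systems. Suppose that Proposition \ref{variance} gives $\beta$ and $\tilde\beta$ for two pairs with the same $\cB$. Then $\beta(P)-\tilde\beta(P)$ depends only on $B$, for general $(B,P)\in Y(k)$. Since $Y_2\to W\times W$ is connected, $\beta-\tilde\beta$ takes the same value at $P$ and $P'$ for a general pair $(P,P')$. Hence it is constant on the $k$-points of a dense open subset of $W$. The same argument applies to two pairs with the same $\cC$. We absorb these constants into the functions $a$ and $a'$.

Now consider the space of general tuples $(B_i),(C_j)$ in $\prod\cB_i\times\prod R\cC_j$, together with an ordering of the moving points of every pair $(B_i,C_j^\sigma)$. It is geometrically irreducible: fix the $B_i$, and apply Lemma \ref{monodromy} to each $\sigma\cC_j$ with $Q$ empty. Each of the flags $(B_i,P)$ and $(C_j,P)$, with $P$ one of the moving points, defines a dominant map from this space to a flag variety. So there is a $k$-point at which all these flags are general. Renormalize $z$ by subtracting $a(B_i)$ on $B_i$ and $a'(C_j)$ on $C_j$. At a moving point we then have $z(B_i,P)=\beta(P)=z(C_j,P)$, which gives (1).

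The systems $\cB_0$ and $\cC_0$ have no base points, so (1) gives $\pair{B_0}{C_j}=\pair{B_i}{C_0}=0$. There are positive integers $x,y,x',y'$ such that $xB_i-yB_0$ is the divisor of an element of $F^*$ and $x'C_j-y'C_0$ is principal. As $z$ is balanced, $xx'\pair{B_i}{C_j}=0$.
\end{proof}

\section{Symbols and cyclic algebras}\label{proofs}

\subsection{Cycles on a nodal curve}

Proposition \ref{variance} concerns general flags only. To reach a given curve, we compare it with a general curve that approximates it at finitely many points.

\begin{proposition}\label{cycles}
Let $E\in|\cO(m)|$ be a reduced curve, defined over $k$, whose only geometric singularities are nodes. Let $f=(f_D)$ be a cycle supported on $E$. Then a nonzero multiple of $f$ lies in $\partial\{F^*,\bar F^*\}$.
\end{proposition}

\begin{proof}
By linear duality and \S\ref{weightdef}, it suffices to show that $z(f)=0$ for every balanced weight $z$. Let $h_E$ be an equation of $E$ over $k$.

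\medskip\noindent
\emph{Step 1. The systems of the second kind.} By weak approximation, there is $\xi\in\bar F^*$ which restricts to $f_D$ on every component $D$ of $E$. Write $\xi=s/s'$, where $s$ and $s'$ are sections of $\cO(m+e)$ that vanish on no component of $E$, and $e\ge7$. The systems
\begin{equation*}
\cC=\bar k\,s+h_E\,H^0(\bar S,\cO(e)),\qquad\cC'=\bar k\,s'+h_E\,H^0(\bar S,\cO(e))
\end{equation*}
are $7$-rich. Their general members cut out on $E$ the same divisors as $s$ and $s'$. Let $\Pi\subset E(\bar k)$ be a finite Galois-stable set containing the zeros of $ss'$ on $E$.

For each node $P$ of $E$ lying in $\Pi$, choose one of the two tangent directions. Take two more $7$-rich systems whose only base point is $P$. The system $\cC_P$ consists of the curves of some large degree through $P$. The system $\cC_P'$ consists of those which also contain the chosen tangent direction. Let $k'/k$ be a finite extension over which all these systems are defined.

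\medskip\noindent
\emph{Step 2. The systems of the first kind.} Fix an integer $M\ge3$ larger than the intersection number of $E$ with a member of $\cC$. Let $\cI$ be the ideal of $\Pi$. For large $N$, choose a section $t$ of $\cO(N-m)$, defined over $k$, with no zero on $\Pi$. Put
\begin{equation*}
\cB=\bar k\,th_E+H^0(\bar S,\cI^M(N)).
\end{equation*}
For each node $P\in\Pi$, let $\cB_P$ be the system of members of $|\cO(N)|$ through the Galois orbit of $P$. When $N$ is large, these systems are of the first kind. Their base loci are $\Pi$ and the orbit of $P$, respectively.

Apply Corollary \ref{choice} to all these systems, together with the complete system $\cB_0=|\cO(N)|$. We obtain general curves $B,B_P,B_0$ and $C,C',C_P,C_P'$, and a renormalized $z$. At each point $P\in\Pi$, the curves $B$ and $E$ have local equations which are congruent modulo $\mathfrak m_P^M$. So $B$ is smooth at $P$ if $E$ is, and otherwise has a node with the same tangents. At a node $P$, the curves $B_P$, $C_P$ and $C_P'$ are smooth, and $C_P$ is transversal to both tangents.

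\medskip\noindent
\emph{Step 3. At a point of $\Pi$, all branches of $B$ have the same weight.} Only a node $P$ needs an argument. Let $x_1$ and $x_2$ be the weights of the two branches of $B$, the first being in the chosen direction. Put $y=z(B_P,P)$. By Corollary \ref{choice}, the pairings of $B$ and $B_P$ with $C_P$ and $C_P'$ vanish, and only the point $P$ contributes to them. The pairings with $B_P$ give $z(C_P,P)=z(C_P',P)=y$, by \eqref{smoothcase}. The pairings with $B$ then give
\begin{equation*}
x_1+x_2=2y,\qquad jx_1+x_2=(j+1)y,
\end{equation*}
where $j\ge2$ is the order of contact of $C_P'$ with the first branch. Hence $x_1=x_2$. For every $P\in\Pi$, write $x_P$ for the common weight.

\medskip\noindent
\emph{Step 4. Comparison of $E$ and $B$.} Let $P\in\Pi$, and let $\delta$ be a branch of $C$ or $C'$ centred at $P$. Since $(\delta\cdot E)<M$, we have $(\delta\cdot B)=(\delta\cdot E)$. So the branches of $C$ and $C'$ contribute equally to $\pair{E}{C-C'}_P$ and to $\pair{B}{C-C'}_P$. Moreover, the branches of $B$ contribute
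\begin{equation*}
x_P\,\bigl(B\cdot(C-C')\bigr)_P=x_P\,\bigl(E\cdot(C-C')\bigr)_P=x_P\sum_{\delta\text{ at }P}\ord_\delta f=0,
\end{equation*}
because $f$ is a cycle. The branches of $E$ contribute $\sum_{\delta\text{ at }P}z(\delta)\ord_\delta f$.

Points outside $\Pi$ contribute to neither pairing: for $E$ this is the definition of $\Pi$, and for $B$ it is Corollary \ref{choice}(1). Therefore
\begin{equation*}
z(f)=\pair{E}{C-C'}-\pair{B}{C-C'} .
\end{equation*}
The second term vanishes by Corollary \ref{choice}(2). For the first, note that $NE-mB_0$ is the divisor of an element of $F^*$, and that $C-C'$ is principal. So $N\pair{E}{C-C'}=m\pair{B_0}{C-C'}=0$.
\end{proof}

\subsection{Symbols with one entry in the base field}

\begin{proof}[Proof of Theorem \ref{symbols}]
We may replace $k$ by its algebraic closure in $F$. Let $\alpha\in K_2(L)$, and write it as a sum of symbols. By resolution of singularities for surfaces \cite{Lipman}, $F$ has a smooth projective model $S$ over the perfect field $k$. After blowing up closed points, we may assume that the divisors of the entries of the symbols, and all their conjugates, are supported on a nodal curve defined over $k$. By Bertini's theorem we can add a smooth transversal curve and obtain a curve $E$ as in Proposition \ref{cycles}.

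The cycle $\partial\alpha$ is supported on $E$. Hence there is an identity
\begin{equation*}
N\alpha=\sum_j\{b_j,\xi_j\}+\gamma\quad\text{in }K_2(\bar F),\qquad N\ge1,\quad b_j\in F^*,\quad\partial\gamma=0 .
\end{equation*}
The element $\gamma$ comes from an element $\gamma_0$ over the function field $F_0$ of a model of $\bar S$ over a finite field. The tame symbols of $\gamma_0$ are trivial. The identity, with $\gamma_0$ in place of $\gamma$, already holds over some finite extension $L'\subset\bar F$ of $L$ which contains $F_0$ and the $\xi_j$.

Multiply the identity by the integer $c$ of Lemma \ref{unramified}, and apply the transfer from $L'$ to $L$. The projection formula shows that
\begin{equation*}
cN[L':L]\,\alpha\in\{F^*,L^*\}+\ell^nK_2(L)\qquad\text{for all }n .
\end{equation*}
So every element of $K_2(L)/\{F^*,L^*\}$ has a nonzero integer multiple which is divisible by all powers of $\ell$. The tensor product of such a group with $\QZ$ is zero.
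\end{proof}

\subsection{Cup products and splitting fields}

\begin{proof}[Proof of Theorem \ref{cup}]
The field $k$ is infinite, and its procyclic Galois group has order prime to $\ell$. Hence $L=F(\mu_\ell)$ contains all $\ell$-power roots of unity, and $d=[L:F]$ is prime to $\ell$. By \cite{MS}, the Galois symbol identifies $K_2(L)\otimes\QZ$ with $H^2(L,\QZ(2))$. By Theorem \ref{symbols}, this group is generated by cup products of elements of $F^*$ with classes in $H^1(L,\QZ(1))$. All Tate twists are isomorphic over $L$. So for $\alpha\in H^2(F,\QZ(i))$ we can write
\begin{equation*}
\alpha_L=\sum_jb_j\cup\chi_j,\qquad b_j\in F^*,\quad\chi_j\in H^1(L,\QZ(i-1)).
\end{equation*}
Corestriction gives $d\alpha=\sum_jb_j\cup\cores\chi_j$. Multiplication by $d$ is invertible on $\ell$-primary groups, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{splitting}]
If $\ell=p$, then $\alpha$ is already the class of a cyclic algebra of $p$-power degree \cite[Chapter VII]{Albert}. Suppose that $\ell\ne p$. For (1) we may assume that $F$ is finitely generated. If its transcendence degree is at most one, then $\alpha$ is cyclic by class field theory. Otherwise, apply Theorem \ref{cup} to $Fk$, with $k=\bigcup_n\bbF_{p^{\ell^n}}$ and $i=1$. The resulting expression for $\alpha$ is defined, and valid, over $F'=F\cdot\bbF_{p^{\ell^n}}$ for some $n$. This proves (1).

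The extension $F'/F$ is cyclic of $\ell$-power degree. Let $F''/F'$ be the abelian extension cut out by the characters occurring in (1) and their conjugates under $\Gal(F'/F)$. It splits $\alpha$, it is Galois over $F$, and $\Gal(F''/F)$ is a metabelian $\ell$-group. This proves (2). A nontrivial finite $\ell$-group has a quotient of order $\ell$, so (3) follows.
\end{proof}

\section{Examples and relations with earlier work}\label{examples}

\subsection{Large cyclotomic degree}

Let $S$ be any surface over $\bbF_2$, let $F=\bbF_2(S)$, and let $\ell=11$. Then $[F(\mu_{11}):F]=10$, so the results of Merkurjev \cite{Merkurjev} and Matzri \cite{Matzri} do not apply. Theorem \ref{splitting} gives every class in $\Br(F)\{11\}$ a Galois splitting field of $11$-power degree. This includes the unramified classes, which cannot be reached by splitting ramification.

\subsection{Curves over $p$-adic fields}

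For prime $\ell\ne p$, Saltman \cite{Saltman} proved that division algebras of degree $\ell$ over the function field of a $p$-adic curve are cyclic. Brussel, McKinnie and Tengan \cite{BMT} wrote each class of period prime to $p$ as a sum of two cyclic classes. In that setting a regular proper model has trivial Brauer group, so a class is determined by its ramification. A projective surface over a finite field may have nontrivial Brauer group. Lemma \ref{unramified} is our substitute: with divisible coefficients, it is enough to control tame symbols in $K_2$.

\subsection{The scope of the method}\label{limits}

The variance computation uses real numbers, so it says nothing about the torsion of $K_2(L)/\{F^*,L^*\}$. For this reason the cyclic algebras in Theorem \ref{cup} may have degree larger than the period of the class, and we do not bound their number. We also do not know whether the constant extension in Theorem \ref{splitting}(1) can be omitted.

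Dimension two is used because two divisors then meet in points, and each point lies on many members of each system. In higher dimension two general divisors meet in an irreducible subvariety, and the identity \eqref{identity} has only one term on each side. The finite subfields of $k$ supply the finite probability spaces. Question \ref{Q2} in higher transcendence degree, or in characteristic zero, would require a further idea.

\end{document}
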